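\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Pos}{\mathcal P}
\newcommand{\e}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Noncommutative $L_p$ spaces and nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Banach space can embed coarsely into a Hadamard space
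without embedding coarsely into a Hilbert space. The trace class is an
example, and so are the uniformly convex Schatten classes $S_p$ with
$1<p<2$. More precisely, for every $p\in(0,2]$ and every von Neumann
algebra $\M$ there are a Hadamard space $(Y,d_Y)$ and a mapping
$f:L_p(\M)\to Y$ such that
$$
d_Y\big(f(S),f(T)\big)^2=\|S-T\|_p^p\qquad\text{for all }S,T\in L_p(\M).
$$
Thus Schoenberg's embedding theorem holds for noncommutative $L_p$
spaces once its flat target is replaced by a nonpositively curved one.
We also prove that if a symmetric sequence space embeds coarsely into a
Hilbert space, then its unitary ideal embeds coarsely into a Hadamard
space, and we determine which Orlicz ideals admit such an embedding.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complete metric space $(Y,d_Y)$ is a \emph{Hadamard space}, or a
complete $CAT(0)$ space, if for all $x,y\in Y$ there is $m\in Y$ such that
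\begin{equation}\label{eq:CN}
\forall\, z\in Y,\qquad
d_Y(z,m)^2+\frac14 d_Y(x,y)^2\le \frac12 d_Y(z,x)^2+\frac12 d_Y(z,y)^2 .
\end{equation}
A metric space $(X,d_X)$ \emph{embeds coarsely} into $(Y,d_Y)$ if there
are $f:X\to Y$ and nondecreasing functions
$\omega,\Omega:[0,\infty)\to[0,\infty)$, with $\omega$ unbounded, such that
\begin{equation}\label{eq:coarse}
\forall\, x,y\in X,\qquad
\omega\big(d_X(x,y)\big)\le d_Y\big(f(x),f(y)\big)\le \Omega\big(d_X(x,y)\big).
\end{equation}
For $p\in(0,\infty)$, the Schatten class $S_p$ consists of the compact
operators $T$ on complex $\ell_2$ whose singular values
$s(T)=(s_j(T))_{j=1}^\infty$ satisfy
$\|T\|_p^p=\sum_j s_j(T)^p<\infty$.

Hilbert spaces are Hadamard spaces, but coarse embeddability into a
Hadamard space is the weaker property: there are Hadamard spaces that
contain expanders \cite{Gro01,Kon12,MN15}. These examples are built from
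singular cones over graphs of large girth, and they give no information
about Banach spaces, to which we now turn.

For Hilbertian targets the situation is understood. By a theorem of
Randrianarivony \cite{Ran06}, which builds on \cite{AMM85}, a Banach
space embeds coarsely into a Hilbert space if and only if it is
isomorphic to a linear subspace of some $L_0(\mu)$. The basic example is
due to Schoenberg \cite{Sch38}: for $p\in(0,2]$, the metric
$\|x-y\|_p^{p/2}$ on $L_p(\mu)$ is isometric to a subset of a Hilbert
space. For Hadamard targets, Eskenazis, Mendel and Naor \cite{EMN19}
answered a question of Gromov by finding the first metric spaces that
embed coarsely into no Hadamard space. Their examples include $\ell_p$
for every $p>2$. On the scale of $L_p(\mu)$ spaces, therefore,
nonpositive curvature accommodates exactly the same spaces as Hilbert
space does. This leaves the following question, whose answer has not, to
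our knowledge, been known.

\begin{question}\label{Q:main}
If a Banach space embeds coarsely into a Hadamard space, must it embed
coarsely into a Hilbert space?
\end{question}

The answer is negative, because Schoenberg's theorem has an exact
noncommutative counterpart.

\begin{theorem}\label{thm:main}
Fix $p\in(0,2]$ and a von Neumann algebra $\M$. There exist a Hadamard
space $(Y,d_Y)$ and a mapping $f:L_p(\M)\to Y$ such that
\begin{equation}\label{eq:main}
\forall\, S,T\in L_p(\M),\qquad d_Y\big(f(S),f(T)\big)=\|S-T\|_p^{p/2}.
\end{equation}
In particular, this holds for $S_p=L_p(B(\ell_2))$.
\end{theorem}

It is classical that for $p\in[1,2)$ the space $S_p$ is not isomorphic to
a subspace of $L_0(\mu)$; see Proposition~\ref{prop:no hilbert} below.
Since $S_p$ contains $\ell_p$, Theorem~\ref{thm:main} and \cite{EMN19}
give the following statement.

\begin{corollary}\label{cor:schatten}
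Let $p\in[1,\infty)$. Then $S_p$ embeds coarsely into a Hadamard space if
and only if $p\le 2$, and it embeds coarsely into a Hilbert space if and
only if $p=2$. Hence Question~\ref{Q:main} has a negative answer, even
for uniformly convex spaces.
\end{corollary}

Because \eqref{eq:main} is an identity, every inequality between distances
that is valid in all Hadamard spaces holds for $\|S-T\|_p^{p/2}$, with the
same constant. For example, Ptolemy's inequality shows that all trace class
operators $A,B,C,D$ satisfy
$$
\sqrt{\|A-C\|_1\|B-D\|_1}\le\sqrt{\|A-B\|_1\|C-D\|_1}+\sqrt{\|A-D\|_1\|B-C\|_1}.
$$
The exponent $p/2$ in \eqref{eq:main} cannot be increased, even if one
allows bounded distortion; see Remark~\ref{rem:exponent}.

Throughout, $a\lesssim b$ means that $a\le Cb$ for an absolute constant
$C$, and $a\asymp b$ means that $a\lesssim b\lesssim a$. Subscripts list
the parameters on which $C$ may depend.

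\subsection{Unitary ideals}
The passage from Schoenberg's theorem to Theorem~\ref{thm:main} is an
instance of a general transference principle. By a \emph{symmetric
sequence space} we mean a real Banach space $E$ of sequences in which the
unit vectors $(e_j)_{j=1}^\infty$ form a normalized basis, and whose norm
is invariant under permutations and sign changes of the coordinates. Its
\emph{unitary ideal} $S_E$ is the completion of the finite rank operators
under the norm $\|T\|_E=\|s(T)\|_E$.

\begin{theorem}\label{thm:ideals}
Let $E$ be a symmetric sequence space that is isomorphic to a subspace of
$L_q(\mu)$ for some $q\in(0,2)$. There exist a Hadamard space $(Y,d_Y)$
and $f:S_E\to Y$ such that
$$
\forall\, S,T\in S_E,\qquad d_Y\big(f(S),f(T)\big)\asymp_{E,q}\|S-T\|_E^{q/2}.
$$
Consequently, if a symmetric sequence space $E$ embeds coarsely into a
Hilbert space, then $S_E$ embeds coarsely into a Hadamard space.
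\end{theorem}

With one trivial exception, the target in Theorem~\ref{thm:ideals} cannot
be flat. The next proposition follows from known results, and we include
its short proof for completeness.

\begin{proposition}\label{prop:no hilbert}
If $S_E$ embeds coarsely into a Hilbert space, then the norm of $E$ is
equivalent to the norm of $\ell_2$.
\end{proposition}

For Orlicz ideals we obtain a complete answer. Let
$\varphi:[0,\infty)\to[0,\infty)$ be convex and strictly increasing, with
$\varphi(0)=0$ and $\varphi(1)=1$. Let $E_\varphi$ be the completion of
the finitely supported sequences under the norm
$\|x\|=\inf\{t>0:\ \sum_j\varphi(|x_j|/t)\le1\}$.

\begin{corollary}\label{cor:orlicz}
The following conditions are equivalent.
\begin{enumerate}
\item $S_{E_\varphi}$ embeds coarsely into a Hadamard space.
\item There is $c>0$ such that $\varphi(\lambda s)\ge c\lambda^2\varphi(s)$
for all $\lambda,s\in(0,1]$.
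\item $E_\varphi$ embeds coarsely into a Hilbert space.
\end{enumerate}
\end{corollary}

\subsection{Nonlinear spectral gaps and average distortion}
The embedding of $S_p$ in Theorem~\ref{thm:main} is assembled from
Riemannian symmetric spaces. As a result, $S_p$ satisfies the Poincar\'e
inequality of every expander with at most twice the Hilbertian constant.
This is in contrast to the examples of \cite{Gro01,Kon12,MN15}.

\begin{theorem}\label{thm:gap}
Fix $p\in(0,2]$, an integer $n\ge2$ and $T_1,\ldots,T_n\in S_p$. If
$A=(a_{ij})$ is an $n$ by $n$ symmetric stochastic matrix whose second
largest eigenvalue satisfies $\lambda_2(A)<1$, then
\begin{equation}\label{eq:gap}
\frac1{n^2}\sum_{i,j=1}^n\|T_i-T_j\|_p^p\le
\frac{2}{1-\lambda_2(A)}\cdot\frac1n\sum_{i,j=1}^na_{ij}\|T_i-T_j\|_p^p .
\end{equation}
Moreover, there are $y_1,\ldots,y_n\in\ell_2$ such that
$\|y_i-y_j\|_2^2\le\|T_i-T_j\|_p^p$ for all $i,j$, and
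$$
\sum_{i,j=1}^n\|y_i-y_j\|_2^2\ge\frac12\sum_{i,j=1}^n\|T_i-T_j\|_p^p .
$$
\end{theorem}

For $p\in[1,2]$, embeddings of this kind with bounded average distortion
were constructed by Kush, Nikolov and Tang \cite{KNT21}; see also
\cite{GJXZ26} for Poincar\'e inequalities with values in Schatten
classes. What Theorem~\ref{thm:gap} adds is the constant $2$, valid
throughout the range $p\in(0,2]$.

\subsection{The method and related work}
Along a horocycle in the hyperbolic plane, the distance between two
points is an inverse hyperbolic sine of their horocyclic distance. We use
the matrix version of this fact. The additive group of matrices acts on a
cone of positive definite matrices by unipotent isometries, and the
squared displacement of $T$ is proportional to
$\sum_j\arsinh^2s_j(T)$. The function $\arsinh^2$ is quadratic at zero
and grows more slowly than any power at infinity, so an integral of its
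dilates equals $s^p$.

Integrating over scales is Schoenberg's device \cite{Sch38}. The closest
noncommutative use of it that we know is due to Virosztek \cite{Vir21},
who wrote the quantum Jensen--Shannon divergence as an integral of
squared metrics on the positive cone in order to prove that its square
root is a metric. The geometry of the positive cone that we need is
classical for matrices \cite{Bha07}, and is due to Andruchow and
Larotonda \cite{AL06} for finite von Neumann algebras. The proof of
Theorem~\ref{thm:ideals} also uses a description of symmetric subspaces of
$L_q$ by averages, in the spirit of \cite{BD69,KS85}.

We do not obtain a characterization of all the Banach spaces that embed
coarsely into a Hadamard space. In particular, we do not know whether the
second assertion of Theorem~\ref{thm:ideals} has a converse beyond Orlicz
spaces.

\section{Hadamard kernels}

Given a set $X$, call $K:X\times X\to[0,\infty)$ a \emph{Hadamard kernel}
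if there are a Hadamard space $(Y,d_Y)$ and $f:X\to Y$ with
$K(x,y)=d_Y(f(x),f(y))^2$ for all $x,y\in X$. The pullback of a Hadamard
kernel under any mapping is a Hadamard kernel. Define
\begin{equation}\label{eq:chi}
\forall\, a\ge0,\qquad
\chi(a)=2-2\cos\big(\min\{\sqrt a,\pi\}\big)\asymp\min\{1,a\}.
\end{equation}
The following lemma restates standard constructions.

\begin{lemma}\label{lem:kernels}
Let $X$ be a set.
\begin{enumerate}
\item A linear combination of Hadamard kernels on $X$ with nonnegative
coefficients is a Hadamard kernel.
\item If the restriction of $K:X\times X\to[0,\infty)$ to each finite
subset of $X$ is a pointwise limit of Hadamard kernels, then $K$ is a
Hadamard kernel.
\item Let $(K_t)$ be Hadamard kernels indexed by a measure space
$(\mathcal T,\nu)$. If $t\mapsto K_t(x,y)$ is integrable for all
$x,y\in X$, then $\int K_t\,d\nu(t)$ is a Hadamard kernel.
\item If $K$ is a Hadamard kernel, then so is $\chi\circ K$.
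\end{enumerate}
\end{lemma}

\begin{proof}
Rescalings and $\ell_2$ products of Hadamard spaces are Hadamard spaces,
as one sees from \eqref{eq:CN}. This gives (1).

For (2), fix $x_0\in X$. For each pair $\alpha=(F,k)$, where $k\in\N$ and
$F\subseteq X$ is finite and contains $x_0$, choose a Hadamard space
$(Y_\alpha,d_\alpha)$ and $f_\alpha:F\to Y_\alpha$ with
$|d_\alpha(f_\alpha(x),f_\alpha(y))^2-K(x,y)|\le1/k$ on $F\times F$. Set
$f_\alpha(x)=f_\alpha(x_0)$ for $x\notin F$. The pairs $\alpha$ form a
directed set; take an ultrafilter that contains all of its tails. The
ultralimit of the pointed spaces $(Y_\alpha,f_\alpha(x_0))$ satisfies
\eqref{eq:CN}, and so does its completion
\cite[Chapter~II.3]{BH99}. The mapping $x\mapsto(f_\alpha(x))_\alpha$
realizes $K$.

By (1) and (2), the Hadamard kernels on a finite set $F$ form a closed
convex cone in $\R^{F\times F}$. Such a cone contains the integral of any
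integrable function with values in it. Together with (2), this gives (3).

Finally, a Hadamard space $Y$ is a $CAT(1)$ space. By Berestovskii's
theorem \cite[Theorem~II.3.14]{BH99}, the Euclidean cone over $Y$ is
therefore a $CAT(0)$ space, and its completion is a Hadamard space. The
squared distance between the points $(1,y)$ and $(1,y')$ of the cone is
$\chi(d_Y(y,y')^2)$, which gives (4).
\end{proof}

\section{Unipotent orbits in the positive cone}\label{sec:cone}

Let $\A$ be a von Neumann algebra with a faithful normal finite trace
$\sigma$, and write $\|X\|_2=\sigma(X^*X)^{1/2}$. A reader who is
interested only in Schatten classes and unitary ideals may take all the
algebras in this section to be matrix algebras with their usual trace.

Let $\Pos(\A)$ be the set of positive invertible elements of $\A$, and put
\begin{equation}\label{eq:def d}
d(P,Q)=\big\|\log\big(P^{-1/2}QP^{-1/2}\big)\big\|_2 .
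\end{equation}
We use the following facts; see \cite[Chapter~6]{Bha07} for matrices and
\cite{AL06} in general. The function $d$ is a metric. For every
invertible $g\in\A$, the mapping $P\mapsto gPg^*$ is an isometry of
$(\Pos(\A),d)$. Finally, all self-adjoint $X,Z\in\A$ satisfy
\begin{equation}\label{eq:EMI}
d\big(e^X,e^Z\big)\ge\|X-Z\|_2 .
\end{equation}

It follows that the completion of $\Pos(\A)$ is a Hadamard space. Indeed,
given $P,Q\in\Pos(\A)$, put $R=P^{-1/2}QP^{-1/2}$ and $X=\frac12\log R$.
The isometry induced by $g=R^{-1/4}P^{-1/2}$ sends $P$ and $Q$ to
$e^{-X}$ and $e^X$. These points are joined by the geodesic
$t\mapsto e^{tX}$, whose midpoint is $1$, and by \eqref{eq:EMI} every
self-adjoint $Z$ satisfies
$$
d(e^Z,1)^2+\frac{d(e^{-X},e^X)^2}{4}
=\frac{\|Z+X\|_2^2+\|Z-X\|_2^2}{2}
\le\frac{d(e^Z,e^{-X})^2+d(e^Z,e^X)^2}{2}.
$$

From now on we write
\begin{equation}\label{eq:kappa}
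\forall\, s\ge0,\qquad \kappa(s)=(\arsinh s)^2=\log^2\big(s+\sqrt{1+s^2}\big).
\end{equation}

\begin{lemma}\label{lem:unipotent}
Let $\M$ be a von Neumann algebra with a faithful normal finite trace
$\tau$, and equip $\A=M_2(\M)$ with the trace $\Tr\otimes\tau$. For
$T\in\M$ define
$$
u(T)=\begin{pmatrix}1&2T\\0&1\end{pmatrix}
\qquad\text{and}\qquad \Phi(T)=u(T)u(T)^*\in\Pos(\A).
$$
Then
\begin{equation}\label{eq:displacement}
\forall\, S,T\in\M,\qquad d\big(\Phi(S),\Phi(T)\big)^2=8\,\tau\big(\kappa(|S-T|)\big).
\end{equation}
In particular, $(S,T)\mapsto\tau(\kappa(r|S-T|))$ is a Hadamard kernel on
$\M$ for every $r\ge0$.
\end{lemma}

\begin{proof}
We have $u(S)u(T)=u(S+T)$. So the isometry induced by $g=u(-T)$ sends
$\Phi(S)$ to $\Phi(S-T)$ and $\Phi(T)$ to $1$, and it suffices to compute
$d(\Phi(T),1)$.

Since $\M$ is finite, we can write $T=U|T|$ with $U\in\M$ unitary. Then
$u(T)=Wu(|T|)W^*$ for the unitary
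$W=\left(\begin{smallmatrix}U&0\\0&1\end{smallmatrix}\right)$, and hence
$d(\Phi(T),1)=d(\Phi(|T|),1)$. The element $\Phi(|T|)$ is obtained by
applying to $|T|$, entry by entry, the matrix-valued function
$$
G(s)=\begin{pmatrix}1+4s^2&2s\\2s&1\end{pmatrix}.
$$
The matrix $G(s)$ has determinant $1$ and trace $2+4s^2$. Its eigenvalues
are therefore $e^{\pm\ell}$, where $2\cosh\ell=2+4s^2$, that is,
$\ell=2\arsinh s$. Thus $\Tr\big((\log G(s))^2\big)=8\kappa(s)$. If $\nu$
denotes the spectral measure of $|T|$ with respect to $\tau$, then the
functional calculus gives
$$
d\big(\Phi(|T|),1\big)^2=\int\Tr\big((\log G(s))^2\big)\,d\nu(s)
=8\,\tau\big(\kappa(|T|)\big).
$$
This proves \eqref{eq:displacement}. For the last assertion, use the
mapping $T\mapsto\Phi(rT)$ and rescale the metric.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Since $L_2(\M)$ is a Hilbert space, we may assume that $p\in(0,2)$. We
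have $\kappa(s)\le s^2$ and $\kappa(s)\le\log^2(1+2s)$, so the constant
$$
c_p=\int_0^\infty\frac{\kappa(v)}{v^{1+p}}\,dv
$$
is finite and positive. The substitution $v=s/t$ shows that
\begin{equation}\label{eq:scalar}
\forall\, s\ge0,\qquad s^p=\frac1{c_p}\int_0^\infty\kappa\Big(\frac st\Big)t^{p-1}\,dt .
\end{equation}

Suppose first that $\M$ has a faithful normal finite trace $\tau$.
Integrating \eqref{eq:scalar} against the spectral measure of $|S-T|$ and
using Tonelli's theorem, we get
\begin{equation}\label{eq:representation}
\forall\, S,T\in\M,\qquad
\|S-T\|_p^p=\frac1{c_p}\int_0^\infty
\tau\Big(\kappa\Big(\frac{|S-T|}{t}\Big)\Big)t^{p-1}\,dt .
\end{equation}
By Lemma~\ref{lem:unipotent} and Lemma~\ref{lem:kernels}(3),
$\|S-T\|_p^p$ is a Hadamard kernel on $\M$. This kernel is continuous on
$L_p(\M)\times L_p(\M)$, because it is a metric when $p\le1$ and a power
of a metric when $p\ge1$. As $\M$ is dense in $L_p(\M)$,
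Lemma~\ref{lem:kernels}(2) shows that it is a Hadamard kernel on
$L_p(\M)$.

The same approximation argument applies to any space that contains a
dense increasing union of such spaces. This settles the case of $S_p$, in
which $\bigcup_nM_n(\C)$ is dense.

For a general von Neumann algebra we use Haagerup's reduction theorem
\cite[Theorem~3.1]{HJX10}. It states that if $\M$ is $\sigma$-finite and
$p\in(0,\infty)$, then $L_p(\M)$ is isometric to a subspace of a
noncommutative $L_p$ space that is the closure of an increasing union of
isometric copies of spaces $L_p(\M_k,\tau_k)$, where each $\tau_k$ is a
faithful normal finite trace. So the theorem holds for $\sigma$-finite
algebras. Finally, for arbitrary $\M$, every finite subset of $L_p(\M)$
lies in $eL_p(\M)e=L_p(e\M e)$ for some $\sigma$-finite projection
$e\in\M$. One more application of Lemma~\ref{lem:kernels}(2) completes
the proof. \qed

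\begin{remark}\label{rem:exponent}
Suppose that $\theta>0$, that $Y$ is a Hadamard space, and that
$f:S_p\to Y$ satisfies
$\|S-T\|_p^\theta\le d_Y(f(S),f(T))\le D\|S-T\|_p^\theta$ for all $S,T$.
By the quadrilateral inequality and Enflo's induction \cite{Enf69}, for
every mapping of $\{0,1\}^n$ into $Y$ the sum of the squared lengths of
the $2^{n-1}$ diagonals is at most the sum of the squared lengths of the
$n2^{n-1}$ edges. Applied to the diagonal matrices with entries in
$\{0,1\}$, this gives $n^{2\theta/p}\le D^2n$ for every $n$. Hence
$\theta\le p/2$.
\end{remark}

\section{Unitary ideals}

We will use the following consequence of \cite{Ran06} and Nikishin's
factorization theorem (see \cite[Chapter~8]{BL00}):
\begin{equation}\label{eq:nikishin}
\parbox{0.82\textwidth}{\emph{a Banach space that embeds coarsely into a
Hilbert space is isomorphic, as a real space, to a linear subspace of some
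$L_{1/2}(\mu)$.}}
\end{equation}
In particular, the second assertion of Theorem~\ref{thm:ideals} follows
from the first.

\subsection{Proof of Theorem~\ref{thm:ideals}}
Let $J:E\to L_q(\mu)$ be a linear operator with
$\|x\|_E\le\|Jx\|_q\le D\|x\|_E$, and put $f_i=Je_i$. In this proof the
implicit constants may depend on $q$ and $D$, and on nothing else. Fix
$n\in\N$. We first express the norm of $E$ on $\R^n$ through the function
$\kappa$.

If $i_1,\ldots,i_n\in\N$ are distinct, then the symmetry of $E$ and
Khintchine's inequality give, for independent random signs $\e_j$ and
every $x\in\R^n$,
\begin{equation}\label{eq:square function}
\|x\|_E^q\asymp\E_\e\int\Big|\sum_{j=1}^n\e_jx_jf_{i_j}\Big|^qd\mu
\asymp\int\Big(\sum_{j=1}^nx_j^2f_{i_j}^2\Big)^{q/2}d\mu .
\end{equation}
For arbitrary indices, the last integral is at most
$\sum_j|x_j|^q\|f_{i_j}\|_q^q\le nD^q\|x\|_E^q$. Now choose
$i_1,\ldots,i_n$ independently and uniformly from $\{1,\ldots,n^3\}$.
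They fail to be distinct with probability at most $1/(2n)$. Therefore
\begin{equation}\label{eq:iid}
\|x\|_E^q\asymp\int\E\Big(\sum_{j=1}^nx_j^2f_{i_j}(w)^2\Big)^{q/2}d\mu(w).
\end{equation}

For fixed $w$, the variables $|f_{i_1}(w)|,\ldots,|f_{i_n}(w)|$ are
independent copies of a random variable $\xi_w$ that takes finitely many
values. For a continuous $g:[0,\infty)\to[0,\infty)$ define
\begin{equation}\label{eq:def I}
I_g(x)=\int\int_0^\infty
\min\Big\{1,\ \sum_{j=1}^n\E\, g\Big(\frac{|x_j|\xi_w}{t}\Big)\Big\}
\,t^{q-1}\,dt\,d\mu(w).
\end{equation}
A change of variable gives $I_g(\lambda x)=\lambda^qI_g(x)$ for
$\lambda>0$.

\begin{lemma}\label{lem:I kappa}
Every $x\in\R^n$ satisfies $I_\kappa(x)\asymp\|x\|_E^q$.
\end{lemma}

\begin{proof}
Put $\beta(s)=\min\{1,s^2\}$. For $a\ge0$, the integral
$\int_0^\infty(1-e^{-a/t^2})t^{q-1}dt$ equals $a^{q/2}$ times a positive
constant that depends only on $q$. By independence, it follows that
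$$
\E\Big(\sum_{j=1}^nx_j^2f_{i_j}(w)^2\Big)^{q/2}\asymp
\int_0^\infty\Big(1-\prod_{j=1}^n\big(1-b_j(t)\big)\Big)t^{q-1}\,dt,
$$
where $b_j(t)=\E\big[1-e^{-x_j^2\xi_w^2/t^2}\big]\in[0,1]$. All
$b_1,\ldots,b_n\in[0,1]$ satisfy
$$
1-e^{-\sum_jb_j}\le1-\prod_{j}(1-b_j)\le\min\Big\{1,\sum_jb_j\Big\},
$$
and $1-e^{-a}\asymp\min\{1,a\}$ for $a\ge0$. Hence \eqref{eq:iid} yields
\begin{equation}\label{eq:I beta}
I_\beta(x)\asymp\|x\|_E^q .
\end{equation}

It remains to replace the bounded function $\beta$ by the unbounded
function $\kappa$. We claim that
\begin{equation}\label{eq:beta kappa}
\forall\, s\ge0,\qquad
\frac12\beta(s)\le\kappa(s)\le5\sum_{k=0}^\infty(k+1)\beta\big(2^{-k}s\big).
\end{equation}
The first inequality holds because $\arsinh$ is increasing and concave on
$[0,\infty)$, with $\kappa(1)>1/2$. For $s\le1$ the second inequality
follows from $\kappa(s)\le s^2$. If $2^m\le s<2^{m+1}$ for an integer
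$m\ge0$, then $\kappa(s)\le\log^2(2^{m+3})\le(m+3)^2/2$, while the series
is at least $(m+1)(m+2)/2$. This proves \eqref{eq:beta kappa}.

If $a_k\ge1$ and $v_k\ge0$, then
$\min\{1,\sum_ka_kv_k\}\le\sum_ka_k\min\{1,v_k\}$. So
\eqref{eq:beta kappa} and the homogeneity of $I_\beta$ give
$$
\frac12I_\beta(x)\le I_\kappa(x)\le5\sum_{k=0}^\infty(k+1)I_\beta\big(2^{-k}x\big)
=5I_\beta(x)\sum_{k=0}^\infty\frac{k+1}{2^{kq}} .
$$
The lemma now follows from \eqref{eq:I beta}.
\end{proof}

With $\chi$ as in \eqref{eq:chi}, define for $S,T\in M_n(\C)$
$$
K_n(S,T)=\int\int_0^\infty
\chi\Big(\E\Tr\kappa\Big(\frac{\xi_w}{t}|S-T|\Big)\Big)\,t^{q-1}\,dt\,d\mu(w).
$$
By \eqref{eq:chi} and Lemma~\ref{lem:I kappa},
\begin{equation}\label{eq:Kn}
K_n(S,T)\asymp I_\kappa\big(s(S-T)\big)\asymp\|S-T\|_E^q,
\end{equation}
with constants that do not depend on $n$. In particular, the integral is
finite. For fixed $w$ and $t$, the argument of $\chi$ is a Hadamard
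kernel by Lemma~\ref{lem:unipotent} and Lemma~\ref{lem:kernels}(1). By
parts (4) and (3) of Lemma~\ref{lem:kernels}, so is $K_n$.

Let $\Pi_n$ be the projection onto the first $n$ coordinates of $\ell_2$.
Then $\Pi_nT\Pi_n\to T$ in $S_E$ for every $T\in S_E$, because these
compressions are contractions and the convergence holds for operators of
rank one. Fix a free ultrafilter $\mathcal U$ on $\N$ and set
$$
K(S,T)=\lim_{n\to\mathcal U}K_n(\Pi_nS\Pi_n,\Pi_nT\Pi_n).
$$
By Lemma~\ref{lem:kernels}(2), $K$ is a Hadamard kernel on $S_E$, and by
\eqref{eq:Kn} it satisfies $K(S,T)\asymp\|S-T\|_E^q$. \qed

\subsection{Obstructions}
The first of the following two arguments is of a classical type; compare
\cite{KP70}.

\begin{proof}[Proof of Proposition~\ref{prop:no hilbert}]
By \eqref{eq:nikishin} there is a real-linear isomorphic embedding
$J:S_E\to L_{1/2}(\mu)$. Let $f_{ij}$ be the image of the $(i,j)$ matrix
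unit. Multiplying the rows and columns of a finite real matrix
$a=(a_{ij})$ by independent random signs $\e_i$ and $\delta_j$ does not
change its norm. So Khintchine's inequality for double sums gives
$$
\|a\|_E^{1/2}\asymp_J\E\int\Big|\sum_{i,j}\e_i\delta_ja_{ij}f_{ij}\Big|^{1/2}d\mu
\asymp\int\Big(\sum_{i,j}a_{ij}^2f_{ij}^2\Big)^{1/4}d\mu .
$$
Thus two real matrices whose entries have the same absolute values have
comparable norms. Let $n$ be a power of $2$, let $(h_{ij})$ be an $n$ by
$n$ orthogonal matrix with entries $\pm1/\sqrt n$, and let $x\in\R^n$.
The matrix $(x_ih_{ij})$ has singular values $|x_1|,\ldots,|x_n|$. The
matrix $(x_i|h_{ij}|)$ has rank at most one, and its largest singular
value is $\|x\|_2$. Hence $\|x\|_E\asymp_J\|x\|_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orlicz}]
Under condition (2), the function $t\mapsto\varphi(\sqrt t)$ is
equivalent on $[0,1]$ to a concave function. By a theorem of Bretagnolle
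and Dacunha-Castelle \cite{BD69}, $E_\varphi$ is then isomorphic to a
subspace of $L_1$, so (3) follows from Schoenberg's theorem.
Theorem~\ref{thm:ideals} shows that (3) implies (1).

To prove that (1) implies (2), we use the sharp metric cotype inequality
of \cite{EMN19} in the following form. If $(Y,d_Y)$ is a Hadamard space,
$m\in\N$ is even and $n=m^2$, then every $F:\Z_{2m}^n\to Y$ satisfies
\begin{equation}\label{eq:EMN}
\E\,d_Y\big(F(x+me_j),F(x)\big)^2\lesssim\E\,d_Y\big(F(x+\e),F(x)\big)^2,
\end{equation}
where $x\in\Z_{2m}^n$, $j\in\{1,\ldots,n\}$ and $\e\in\{-1,1\}^n$ are
independent and uniform.

Let $f:S_{E_\varphi}\to Y$ satisfy \eqref{eq:coarse}. Write
$r_k=\varphi^{-1}(1/k)$, so that the $k$ by $k$ identity matrix $1_k$ has
norm $1/r_k$. For $k\in\N$ and $x\in\Z_{2m}^n$ put
$$
T_x=\frac{m\,r_{nk}}{\pi}\bigoplus_{j=1}^ne^{\pi ix_j/m}1_k .
$$
Then $\|T_{x+\e}-T_x\|\le1$ and
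$\|T_{x+me_j}-T_x\|=2mr_{nk}/(\pi r_k)$. Applying \eqref{eq:EMN} to
$F(x)=f(T_x)$ gives $\omega(2mr_{nk}/(\pi r_k))\lesssim\Omega(1)$. Since
$\omega$ is unbounded, there is $C\ge1$, independent of $m$ and $k$, such
that $r_{m^2k}\le Cr_k/m$. Equivalently,
\begin{equation}\label{eq:orlicz discrete}
\varphi\Big(\frac{Cr_k}{m}\Big)\ge\frac1{m^2k}.
\end{equation}
Given $\lambda,s\in(0,1]$, take $k=\lceil1/\varphi(s)\rceil$ and an even
$m\in[C/\lambda,(C+2)/\lambda]$. Then $r_k\le s$ and $k\le2/\varphi(s)$,
so \eqref{eq:orlicz discrete} gives
\[
\varphi(\lambda s)\ge\varphi\Big(\frac{Cr_k}{m}\Big)
\ge\frac{\lambda^2\varphi(s)}{2(C+2)^2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}

By the variational characterization of $\lambda_2(A)$, any vectors
$X_1,\ldots,X_n$ in a Hilbert space satisfy
\begin{equation}\label{eq:hilbert gap}
\frac1{n^2}\sum_{i,j=1}^n\|X_i-X_j\|_2^2\le
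\frac1{1-\lambda_2(A)}\cdot\frac1n\sum_{i,j=1}^na_{ij}\|X_i-X_j\|_2^2 .
\end{equation}
This gives \eqref{eq:gap} for $p=2$. For $p<2$ we transfer
\eqref{eq:hilbert gap} to the positive cone by passing to the tangent
space at a barycenter, as in \cite{Wan00,IN05}.

Let $P_1,\ldots,P_n$ be positive definite matrices of the same size. The
function $Z\mapsto\sum_id(Z,P_i)^2$ has a minimizer $Z$, and this
minimizer satisfies $\sum_i\log(Z^{-1/2}P_iZ^{-1/2})=0$; see
\cite[Chapter~6]{Bha07}. After applying the isometry induced by
$Z^{-1/2}$, we may assume that $P_i=e^{X_i}$ with $\sum_iX_i=0$. Since
$d(P_i,P_j)\le\|X_i\|_2+\|X_j\|_2$, it follows from
\eqref{eq:hilbert gap} and \eqref{eq:EMI} that
\begin{multline}\label{eq:cone gap}
\frac1{n^2}\sum_{i,j=1}^nd(P_i,P_j)^2\le\frac4n\sum_{i=1}^n\|X_i\|_2^2
=\frac2{n^2}\sum_{i,j=1}^n\|X_i-X_j\|_2^2\\
\le\frac2{1-\lambda_2(A)}\cdot\frac1n\sum_{i,j=1}^na_{ij}d(P_i,P_j)^2 .
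\end{multline}

By density, it suffices to prove \eqref{eq:gap} when $T_1,\ldots,T_n$ are
finite matrices. Apply \eqref{eq:cone gap} to $P_i=\Phi(T_i/t)$, multiply
by $t^{p-1}/(8c_p)$ and integrate over $t\in(0,\infty)$. By
\eqref{eq:displacement} and \eqref{eq:representation}, the result is
\eqref{eq:gap}.

For the second assertion we use Naor's duality theorem
\cite[Corollary~1.4]{Nao14}. It states that if the squared distances of a
metric space satisfy \eqref{eq:hilbert gap} for every $A$, with the right
hand side multiplied by a constant $K\ge1$, then for every $D>K$ any $n$
of its points admit a $1$-Lipschitz mapping into $\ell_2$ that retains at
least a $1/D$ fraction of the sum of their squared distances. By
\eqref{eq:gap}, this applies to the metric $\|S-T\|_p^{p/2}$ with $K=2$.
The images may be taken in $\R^n$ with $y_1=0$, so we can let $D\to2$ and
pass to a convergent subsequence. \qed

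\end{document}
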